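\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{P}}
\newcommand{\zm}{\mathcal{Z}}
\newcommand{\hh}{\hat h}
\newcommand{\hp}{h_{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Positive definite functions and zeros of exponential sums]{Strictly positive definite functions and a subexponential bound in the Skolem--Mahler--Lech theorem}
\author{Claude}
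\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how many frequencies a positive definite function on the circle needs in order to be strictly positive on $n$ given points. This amounts to counting the integer zeros of exponential sums. Our main result is that a non-degenerate simple linear recurrence of order $n$ over $\C$ has at most $C\exp(n^{0.99})$ zeros. The best published bound is $\exp(O(n^5\log n))$. We deduce a finite form of the ubiquity criterion for the groups $F\times\T^r$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact abelian group, and write $\p(G)$ for its continuous positive definite functions. Each $f\in\p(G)$ is a sum $\sum_{\gamma\in K}a_\gamma\gamma$ with $a_\gamma>0$, and we call $K\subset\widehat G$ the spectrum of $f$. For distinct $x_1,\dots,x_n\in G$ one has
\begin{equation}\label{eq:form}
\sum_{i,j=1}^n c_i\overline{c_j}f(x_j^{-1}x_i)=\sum_{\gamma\in K}a_\gamma\Big|\sum_{i=1}^n c_i\gamma(x_i)\Big|^2 .
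\end{equation}
Thus $f$ is strictly positive definite iff no nonzero trigonometric polynomial on $\widehat G$ vanishes on $K$.

For $G=F\times\T^r$ with $F$ finite, Emonds and F\"uhr \cite{EF} proved that this happens iff $K$ is ubiquitous, that is, meets every coset of every subgroup of finite index. They used Laurent's extension \cite{L} of the Skolem--Mahler--Lech theorem; for the circle see also \cite{Pi}. The criterion is qualitative. An interpolation problem involves only $n$ points, and one would like to know how large a spectrum suffices for them. Ron and Sun \cite{RS} reduced this question, for the circle, to one about the integer zeros of exponential sums
\[
u(k)=\sum_{i=1}^n c_i\alpha_i^k\qquad(k\in\Z).
\]
We allow arbitrary $\alpha_i\in\C^*$, and call $\alpha=(\alpha_1,\dots,\alpha_n)$ and $u$ {\bf non-degenerate} if no quotient $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. These sums are the non-degenerate simple linear recurrences. Let $\zm(n)$ be the largest number of integer zeros of a nonzero non-degenerate sum with at most $n$ terms.

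Evertse, Schlickewei and Schmidt \cite{ESS} proved that $\zm(n)$ is finite, with the bound $\exp((6n)^{3n})$. Amoroso and Viada \cite{AV1} lowered this to $\exp(O(n^5\log n))$, which is the best bound we know of in the literature. Bavencoffe and B\'ezivin \cite{BB} gave examples with about $n^2/2$ zeros. We show that the growth is slower than exponential.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $\zm(n)\le C\exp(n^{0.99})$ for all $n$.
\end{theorem}

For positive definite functions this gives the following finite form of ubiquity.

\begin{corollary}\label{cor:spd}
Let $G=F\times\T^r$, let $f\in\p(G)$ have spectrum $K\subset\widehat F\times\Z^r$, and let $x_1,\dots,x_n\in G$ be distinct. Choose $m\ge1$ such that $\zeta^m=1$ whenever a root of unity $\zeta$ is a $\T$-coordinate of some $x_j^{-1}x_i$. Suppose that in each coset of $\{1\}\times m\Z^r$, the set $K$ contains a product $\{\chi\}\times K_1\times\dots\times K_r$ with all $|K_l|>C\exp(n^{0.99})$. Then the matrix $(f(x_j^{-1}x_i))$ is positive definite.
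\end{corollary}

In particular, if no two of $x_1,\dots,x_n\in\T$ differ by a root of unity, then \emph{any} spectrum with more than $C\exp(n^{0.99})$ elements will do.

We have not optimised the exponent $0.99$, and we do not know whether $\zm(n)$ is polynomial. We also do not treat recurrences with repeated roots; for these, Schmidt's bound \cite{S} was made doubly exponential in \cite{AV2}. Recent work on computing the zeros (see \cite{K} and its references) gives bounds that depend on the size of the data, and is not used here.

The idea of the proof is as follows. To a finite set $W$ of zeros we attach the space of all sums with the same $\alpha$ that vanish on $W$. Splitting $W$ into pieces enlarges this space. If each splitting raises the dimension only by one, the resulting bound is at best exponential. We show that the dimension can be raised by about $n^{1/99}$ at a time, unless the distance between two pieces has one of a few exceptional orders of magnitude. These are detected on small random subsets of the $\alpha_i$, so there are far fewer than $n$ of them. They do not depend on $W$, so each is paid for only once along a chain of nested pieces.

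Several ingredients have well-known sources. Theorem \ref{thm:scales}, which counts the exceptional magnitudes, follows the scheme of Faltings and W\"ustholz \cite{FW}: a law of large numbers, an auxiliary polynomial, and a descent by the product theorem. Weights of monomial bases are used as in Evertse and Ferretti \cite{EvF1}. Their interval theorem \cite{EvF2} is a statement of the same kind for linear forms, with a count exponential in the dimension. Coefficients of small height appear in \cite{RV}, and for three terms in \cite{Sh}. We need a count polynomial in the number of variables, and obtain it by working on thickenings of the subvarieties that occur in the descent. Splitting a sum according to the heights of the $\alpha_i/\alpha_j$ goes back to \cite{SSW}, and Lemma \ref{lem:small} uses the discriminant argument of \cite{Mi,Bi}.

Section \ref{sect:prelim} contains the facts on heights that we need, and disposes of zeros that lie close together. Section \ref{sect:scales} proves the approximation theorem. In Section \ref{sect:sums} we apply it twice and derive Theorem \ref{thm:main} and its corollary.

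\section{Preliminaries and generalities}\label{sect:prelim}

Implied constants are absolute unless stated otherwise. The {\bf scale} of a positive integer $k$ is $\lfloor\log_2k\rfloor$, and $\|\cdot\|$ is the maximum norm on $\R^t$. Products and powers of vectors are taken coordinatewise.

It suffices to prove Theorem \ref{thm:main} for algebraic $\alpha_i$ and $c_i$. Indeed, assume that all $c_i\neq0$, and consider the irreducible variety with coordinate ring $\Qb[\alpha_i^{\pm1},c_i^{\pm1}]$. A transcendental quotient $\alpha_i/\alpha_j$ is a nonconstant function on it, and hence has modulus $1$ only on a closed, nowhere dense set of complex points. Specialising at an algebraic point outside these sets preserves non-degeneracy and all zeros.

\subsection{Heights}
Sums over $v$ run over the places of a number field $\mathbb K$ containing the numbers in question. The absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $\nu_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. For $x\in\Qb^N$ put
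\[
h(x)=\sum_v\nu_v\log\max(1,|x_1|_v,\dots,|x_N|_v).
\]
Omitting the $1$ gives the projective height $\hp(x)\ge0$ of a nonzero vector, or of a polynomial. For $\beta\in\Qb^*$ we have $\sum_v\nu_v\big|\log|\beta|_v\big|=2h(\beta)$. If $\alpha$ is non-degenerate, then $h(\alpha_i/\alpha_j)$ is a metric on the indices.

Let $\delta_0\ne0,\delta_1,\dots,\delta_l$ be, up to sign, minors of a matrix with rows $y_1,\dots,y_r\in\Qb^n$. The product formula gives
\begin{equation}\label{eq:minors}
h(\delta_1/\delta_0,\dots,\delta_l/\delta_0)\le h(y_1)+\dots+h(y_r)+\log n!\,.
\end{equation}

For $\alpha\in(\Qb^*)^n$ and finite $W\subset\Z$, let
\[
V(W)=\Big\{c\in\Qb^n:\sum_ic_i\alpha_i^k=0\text{ for all }k\in W\Big\},\qquad\kappa(W)=\dim V(W).
\]
Dividing all $\alpha_i$ by one of them does not change $V(W)$. Also $V(W-L)=\alpha^LV(W)$.

\begin{lemma}\label{lem:circuit}
Let $W\subset[-\ell,\ell]$, and let $c\in V(W)$ have minimal nonempty support $S$ and a coordinate equal to $1$. If $h(\alpha_i)\le\delta$ for $i\in S$, then $h(c)\le n^2(\ell\delta+1)$.
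\end{lemma}
\begin{proof}
The matrix $(\alpha_i^k)_{k\in W,i\in S}$ has rank $|S|-1$, and each row has height at most $n\ell\delta$. Apply Cramer's rule to $|S|-1$ independent rows, and use \eqref{eq:minors}.
\end{proof}

\begin{lemma}\label{lem:small}
There is an absolute constant $C_0\geq1$ with the following property. If $\alpha\in(\Qb^*)^n$ is non-degenerate and all $h(\alpha_i)\le\delta$, where $\delta>0$, then a nonzero sum $\sum_ic_i\alpha_i^k$ has at most $C_0n^{10}$ zeros in any interval of length $1/\delta$.
\end{lemma}
\begin{proof}
Let $\E$ denote the mean over the complex embeddings $\iota$. We first show that
\begin{equation}\label{eq:equi}
\Big|\E\,\frac{\iota\beta}{|\iota\beta|}\Big|=O(h(\beta)^{1/4})\qquad\text{if }0<h(\beta)\le1.
\end{equation}
Let $\beta_1,\dots,\beta_D$ be the conjugates of $\beta$. Put $\zeta_j=\beta_j$ if $|\beta_j|\le1$, and $\zeta_j=1/\overline{\beta_j}$ otherwise. Then
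\[
|\beta_j-\beta_l|\le\max(1,|\beta_j|)\max(1,|\beta_l|)\,|1-\zeta_j\overline{\zeta_l}|.
\]
The discriminant of $\beta$ is a nonzero integer, so $\sum_{j\ne l}\log|1-\zeta_j\overline{\zeta_l}|\ge-2D^2h(\beta)$. Take $\rho=D/(D+1)$. Expanding the logarithm, and using $|1-\rho\zeta|\ge\rho|1-\zeta|$ for $|\zeta|\le1$, we find
\[
\rho\Big|\sum_j\zeta_j\Big|^2\le-\sum_{j,l}\log|1-\rho\zeta_j\overline{\zeta_l}|\le2D^2h(\beta)+D+D\log(D+1).
\]
Dobrowolski's bound $1/h(\beta)=O(D\log^3(3D))$ from \cite{D} gives $D^{-1}\log(3D)=O(h(\beta)^{1/2})$. Replacing each $\zeta_j$ by $\zeta_j/|\zeta_j|$ changes the mean by at most $2h(\beta)$. This proves \eqref{eq:equi}.

Now let $\eps=\eps_0n^{-8}$ with a small absolute $\eps_0>0$. It suffices to show that $V(W)=0$ if $W\subset[0,\eps/\delta]$ and $|W|\ge100n^2$. Let $e_i$ be the unit vector $|W|^{-1/2}\big((\iota\alpha_i/|\iota\alpha_i|)^k\big)_{k\in W}$. Applying \eqref{eq:equi} to the numbers $(\alpha_i/\alpha_j)^{k-k'}$, we obtain
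\[
\E\Big(\sum_{i\ne j}|\langle e_i,e_j\rangle|^2+\frac{\eps}{\delta}\sum_i\big|\log|\iota\alpha_i|\big|\Big)\le\frac{n^2}{|W|}+O(n^2\eps^{1/4})+2n\eps\le\frac1{25}.
\]
Choose $\iota$ for which the bracket is at most $1/25$. The matrix with columns $e_i$ then has all singular values above $1/2$. It differs from the matrix with columns $|W|^{-1/2}(\iota\alpha_i^k)_{k\in W}$ by at most $e^{1/25}-1<1/2$ in operator norm. Hence the latter is injective.
\end{proof}

\subsection{A dimension estimate}
\begin{lemma}\label{lem:growth}
Let $U$ be a finite-dimensional subspace of a module over $\Qb[T_1,\dots,T_N]$, and put $U_r=\sum_{|\tau|\le r}T^\tau U$. Then $\dim U_{r'}\ge(r'/r)^N\dim U_r$ for $0<r'\le r$.
\end{lemma}
\begin{proof}
Choose a basis $(y_i)$ of $U$. Order the pairs $(\tau,i)$ by $|\tau|$, then lexicographically by $\tau$, then by $i$. Call a pair standard if $T^\tau y_i$ is not a combination of earlier such vectors. Then $\dim U_r$ is the number of standard pairs with $|\tau|\le r$. For fixed $i$, the standard $\tau$ form a downward closed set.

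View a $\tau$ with $|\tau|\le r$ as a monomial of degree $r$ in $N+1$ variables. Deleting a random factor from a uniformly random such monomial gives a uniformly random monomial of degree $r-1$. So the proportion of these $\tau$ lying in a downward closed set does not increase with $r$. Finally, $\binom{r'+N}{N}/\binom{r+N}{N}\ge(r'/r)^N$.
\end{proof}

\subsection{Tools from Diophantine geometry}
Varieties are irreducible, closed and defined over $\Qb$. For $Y\subset\A^N$, let $\deg Y$ and $h(Y)\ge0$ be the degree and the Faltings--Philippon height of its projective closure. The height of $\A^N$ is $O(N^3)$. So is the height of any component of a hypersurface given by an integer polynomial of degree at most $N$ and length at most $2e^N$. Here the length is the sum of the absolute values of the coefficients. We use three further facts.

(a) The points of height at most $h(Y)+1$ are Zariski dense in $Y$ \cite[Theorem 5.2]{Zh}.

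(b) Every component $Y'$ of $Y\cap Z$ satisfies $\deg Y'\le\deg Y\deg Z$ and, by \cite[Th\'eor\`eme 3]{Ph},
\[
h(Y')\le h(Y)\deg Z+h(Z)\deg Y+(N+1)^2\deg Y\deg Z.
\]

(c) Let $S\subset\Qb^M$ be a subspace defined over a number field $\mathbb K$ and cut out by $l$ linear equations over $\Qb$ of height at most $H$. Then $S$ has a basis whose projective heights sum to at most $l(H+\log M)+O_{\mathbb K}(\dim S)$. This is the Siegel lemma of \cite{BV}; the height of $S$ is at most $l(H+\log M)$, whatever the field containing the equations.

We also need Evertse's explicit version of Faltings' product theorem. Below, $\partial^\tau$ is a partial derivative divided by $\tau!$, and $\tau=(\tau_1,\dots,\tau_m)$ is split into $m$ blocks of length $N$.

\begin{theorem}\label{thm:product}
There is an absolute constant $c_1$ with the following property. Let $m\ge2$, $0<\eta\le1$ and $\Lambda\ge(mN/\eta)^{c_1mN}$, and let $d_1,\dots,d_m$ be positive integers with $d_j\ge\Lambda d_{j+1}$. Let $Q\ne0$ be a polynomial over $\Qb$ on $(\A^N)^m$, of degree at most $d_j$ in the $j$-th block. Suppose that $\partial^\tau Q(x)=0$ whenever $\sum_j|\tau_j|/d_j\le\eta$. Then $Q$ vanishes on a product of varieties $Z_1\times\dots\times Z_m$ that contains $x$ and satisfies
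\[
\deg Z_j\le\Lambda,\qquad d_jh(Z_j)\le\Lambda\,(\hp(Q)+d_1+\dots+d_m).
\]
\end{theorem}

This is a weak form of \cite[Theorems 1 and 2]{E}. To derive it, homogenise $Q$ and choose nested components through $x$ of the loci where $Q$ has index at least $i\eta/(mN+1)$, for $1\le i\le mN+1$. Two consecutive components coincide for dimension reasons, and the cited theorems apply to that component.

\section{An approximation theorem with polynomially many scales}\label{sect:scales}

In this section we fix $1\le t<N$ and $\beta\in(\Qb^*)^t$, and put
\[
w_v=(\log|\beta_i|_v)_{i\le t},\qquad \hh=\hh(\beta)=\sum_v\nu_v\|w_v\|,\qquad\eps=\frac1{100N^4}.
\]
We assume $\hh>0$. Note that $\sum_v\nu_vw_v=0$ and $2\max_ih(\beta_i)\le\hh\le2\sum_ih(\beta_i)$.

The coordinates on $\A^N$ are $X_1,\dots,X_t,A_1,\dots,A_{N-t}$. For $w\in\R^t$, the $w$-weight of a monomial $X^eA^f$ is $\langle e,w\rangle$. A {\bf relation} at $x\in\Qb^N$ is a pair of integer polynomials $F_+,F_-$, of degree at most $N$ and length at most $e^N$, with
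\[
F_+(x)=F_-(x)\ne0 .
\]
Its $w$-gap is the least weight of a monomial of $F_+$ minus the greatest weight of a monomial of $F_-$. Let $g_x(w)$ be the maximum of $0$ and the $w$-gaps of all relations at $x$.

\begin{defi}
An integer $k\ge1/\hh$ is $N$-exceptional for $\beta$ if there is $a\in\Qb^{N-t}$ such that $x=(\beta^k,a)$ satisfies
\begin{equation}\label{eq:exc}
h(a)\le\eps k\hh\qquad\text{and}\qquad\sum_v\nu_v\,g_x(w_v)\ge\hh/N .
\end{equation}
\end{defi}

The vector $a$ may depend on $k$, and the relations may depend on both $k$ and $v$. Unused coordinates of $a$ can be set to zero.

\begin{theorem}\label{thm:scales}
The $N$-exceptional integers for $\beta$ have $O(N^{31})$ different scales.
\end{theorem}

\subsection{Thickened varieties}
For a variety $Y\subset\A^N$, let $E(Y,d,r)$ be the space of polynomials of degree at most $d$, modulo those whose derivatives of order at most $r$ all vanish on $Y$. Its dual is spanned by the functionals $P\mapsto\partial^\tau P(y)$, where $|\tau|\le r$ and $y$ runs through any dense subset of $Y$. Apply Lemma \ref{lem:growth} to the span of the point evaluations, with the transposed derivatives as operators. This gives
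\begin{equation}\label{eq:jets}
\dim E(Y,d,r')\ge(r'/r)^N\dim E(Y,d,r)\qquad(0<r'\le r).
\end{equation}

Let $d$ be a multiple of $1/\eps$, and let $E=E(Y,d,\eps d)$. To each basis of $E$ consisting of monomials $X^eA^f$, attach the mean of the vectors $e/d$. Let $\Delta\subset\R^t$ be the convex hull of these means, and put $\mu(w)=\min_{b\in\Delta}\langle b,w\rangle$. The function $\mu$ is positively homogeneous and $1$-Lipschitz for $\|\cdot\|$.

\begin{lemma}\label{lem:width}
Suppose that $x\in Y$ satisfies the second inequality in \eqref{eq:exc}, and that $F_+=F_-$ on $Y$ for every relation at $x$. Then $\sum_v\nu_v\,\mu(w_v)\le-24\eps\hh$.
\end{lemma}
\begin{proof}
We claim that for each $w$,
\begin{equation}\label{eq:width}
\max_{b\in\Delta}\langle b,w\rangle-\mu(w)\ge\frac{g_x(w)}{4N^2}-\eps N\|w\|.
\end{equation}
We may assume that the right side is positive. Take a relation with gap $g=g_x(w)$, and let $\vartheta$ be the greatest weight in $F_-$. Put $l=d/(2N^2)$ and $r=\eps d$. All monomials of $F_+^l$ have weight at least $l(\vartheta+g)$. On the other hand, $(F_+-F_-)^{r+1}$ vanishes on $Y$ to order $r+1$, so in $E$ we may replace $F_+^l$ by
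\[
\sum_{i\le r}\binom li F_-^{\,l-i}(F_+-F_-)^i .
\]
All monomials of this sum have weight at most $l\vartheta+2rN\|w\|$. Both expressions have degree at most $d/(2N)$.

By Lemma \ref{lem:growth}, the monomials of degree at most $d-d/(2N)$ span a subspace of $E$ of dimension at least $(1-\frac1{2N})^N\dim E\ge\frac12\dim E$. Choose a monomial basis of this subspace and multiply it by $F_+^l$. The products are independent in $E$, because $Y$ is irreducible and $F_+(x)\ne0$. Complete them by monomials to a basis of $E$.

Now expand the exterior product of this basis, once with each of the two expressions for $F_+^l$. Each expansion has a nonzero term, and such a term is a monomial basis of $E$. The total weights of the two bases so obtained differ by at least $\frac12(lg-2rN\|w\|)\dim E$. Division by $d\dim E$ proves \eqref{eq:width}.

Let $b_0$ be the centroid of $\Delta$. By the Minkowski--Radon inequality, $\langle b_0,w\rangle-\mu(w)$ is at least $1/(t+1)\ge1/N$ times the left side of \eqref{eq:width}. Since $\sum_v\nu_v\langle b_0,w_v\rangle=0$, we obtain
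\[
\sum_v\nu_v\,\mu(w_v)\le-\frac{\hh}{4N^4}+\eps\hh=-24\eps\hh.\qedhere
\]
\end{proof}

\subsection{The auxiliary polynomial}
Put
\[
m=\big\lceil2\eps^{-2}\log(4\eps^{-N})\big\rceil,\quad\eta=\frac{\eps}{4mN},\quad\Lambda=\Big(\frac{mN}\eta\Big)^{c_1mN},\quad\Omega=\Lambda^{2+(N+3)mN}.
\]
We take $c_1$ so large that $\Lambda\ge10m\eps^{-N}$, and that $\Lambda$ exceeds the heights $O(N^3)$ mentioned in Section \ref{sect:prelim}. Then
\begin{equation}\label{eq:sizes}
m=O(N^9\log N),\qquad\log\Lambda=O(N^{10}\log^2N),\qquad\log\Omega=O(N^{21}\log^3N).
\end{equation}

\begin{lemma}\label{lem:step}
Let $k_1,\dots,k_m$ be $N$-exceptional, with associated points $x_j=(\beta^{k_j},a_j)$. Assume $k_1\hh\ge\Omega$ and $k_{j+1}\ge\Omega k_j$. Let $Y_j\ni x_j$ be varieties with $h(Y_j)\le Hk_j/k_1$, where $1\le H\le\Omega/\Lambda$. Then there are an index $j$ and a variety $Z$ with
\[
x_j\in Z,\qquad Y_j\not\subset Z,\qquad\deg Z\le\Lambda,\qquad h(Z)\le\Lambda^2Hk_j/k_1 .
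\]
\end{lemma}
\begin{proof}
If some relation at some $x_j$ fails on $Y_j$, take for $Z$ a component through $x_j$ of the hypersurface $F_+=F_-$. So assume that Lemma \ref{lem:width} applies to every $Y_j$.

Let $d$ be a large, sufficiently divisible integer, and put $d_j=d/k_j$. Terms written $O(\log d)$ may depend on all the data except $d$. Let
\[
E=\bigotimes_jE(Y_j,d_j,\eps d_j),\qquad E'=\bigotimes_jE(Y_j,d_j,(\eps-\eta)d_j),\qquad D=\dim E,
\]
and let $\mu_j$ be the function $\mu$ of the $j$-th factor of $E$. By \eqref{eq:jets}, $\dim E'\ge(1-\frac1{4mN})^{mN}D\ge\frac34D$. So the kernel of the surjection $E\to E'$ has dimension at most $D/4$.

\emph{Construction.} Let $\mathcal N$ be an $\eps$-dense subset of $[-1,1]^t$ with at most $\eps^{-N}$ points. For $w\in\mathcal N$, choose in the $j$-th factor a monomial basis that attains $\mu_j(w)$. The products $\prod_jX_j^{e_j}A_j^{f_j}$ of these monomials, where $X_j,A_j$ now denote the $j$-th block of variables, form a basis of $E$. Call such a product $w$-good if
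\begin{equation}\label{eq:good}
\sum_j\langle e_j/d_j,w\rangle\le\sum_j\mu_j(w)+m\eps .
\end{equation}
For a random product, the summands on the left are independent, lie in $[-1,1]$, and have means $\mu_j(w)$. By Hoeffding's inequality, the proportion of products that are not $w$-good is at most $e^{-m\eps^2/2}\le\frac14\eps^N$.

Let $S$ be the space of tuples $(P_w)_{w\in\mathcal N}$ such that $P_w$ is a combination of $w$-good products and all $P_w$ have the same image in $E$. Then $S$ embeds in $E$, and $\dim S\ge\frac34D$. Moreover $S$ is defined over a field of definition of the $Y_j$, which does not depend on $d$.

By (a), the dual of $E$ has a basis of functionals $\partial^\tau|_{(y_1,\dots,y_m)}$ with $h(y_j)\le Hk_j/k_1+1$. In monomial coordinates each of them has height at most $\sum_jd_j(h(y_j)+\log2)\le3mHd_1$. So $S$ is cut out by at most $\eps^{-N}D$ equations of this height. Take a basis of $S$ as in (c). At least $D/2$ of its members have nonzero image in $E'$. One of these, $\mathbf P=(P_w)$, therefore has $\hp(\mathbf P)\le6m\eps^{-N}Hd_1+O(\log d)$. For large $d$ it follows that
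\begin{equation}\label{eq:hP}
\hp(\mathbf P)+2\sum_jd_j\le\Lambda Hd_1\le d\hh .
\end{equation}

\emph{Vanishing.} Let $x=(x_1,\dots,x_m)$, and let $\tau$ satisfy $|\tau_j|\le\eps d_j$ for all $j$. The number $\xi=\partial^\tau P_w(x)$ depends only on the image of $P_w$ in $E$, hence not on $w$. We claim that $\xi=0$.

At a place $v$, compute $\xi$ using a $w\in\mathcal N$ within distance $\eps$ of $w_v/\|w_v\|$, or any $w$ if $w_v=0$. By \eqref{eq:good}, each monomial of $P_w$ satisfies
\[
\log\Big|\prod_j\beta^{k_je_j}\Big|_v=d\sum_j\langle e_j/d_j,w_v\rangle\le d\Big(\sum_j\mu_j(w_v)+3m\eps\|w_v\|\Big),
\]
where $\beta^{k_je_j}$ is the value of $X_j^{e_j}$ at $x_j$. Differentiation adds at most $md\eps\|w_v\|$ to this bound. After summing over $v$, the variables $A_j$ contribute at most $\sum_jd_jh(a_j)\le md\eps\hh$, and the coefficients contribute $\hp(\mathbf P)$. The binomial factors and the number of monomials contribute at most $\sum_jd_j\log2+O(\log d)$. If $\xi\ne0$, then the product formula, Lemma \ref{lem:width} and \eqref{eq:hP} give, for large $d$,
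\[
0\le(-24+3+1+1)\,m\eps\,d\hh+d\hh .
\]
This is false because $m\eps\ge1$. Hence $\xi=0$.

\emph{The new variety.} Let $P$ be any of the $P_w$. Its image in $E'$ is nonzero. So there is $\tau$ with $|\tau_j|\le(\eps-\eta)d_j$ such that $Q=\partial^\tau P$ does not vanish on $Y_1\times\dots\times Y_m$. By the claim, all derivatives of $Q$ of order at most $\eta d_j$ in each block vanish at $x$. By \eqref{eq:hP}, $\hp(Q)+\sum_jd_j\le\Lambda Hd_1$.

Theorem \ref{thm:product} now gives a product $Z_1\times\dots\times Z_m$ through $x$ on which $Q$ vanishes, with $\deg Z_j\le\Lambda$ and $h(Z_j)\le\Lambda^2Hd_1/d_j$. This product does not contain $Y_1\times\dots\times Y_m$, so some $Z_j$ has the required properties.
\end{proof}

Note that the bound for $\deg Z$ does not involve the degrees of the $Y_j$. This is the purpose of the thickening: all derivatives are taken in the ambient space, so the degrees in the following descent stay singly exponential.

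\subsection{Proof of Theorem \ref{thm:scales}}
If the exceptional integers have more than $(m+1)(\log_2\Omega+3)$ scales, we can choose $k_1,\dots,k_m$ as in Lemma \ref{lem:step}. Start with $Y_j=\A^N$ and $H=\Lambda$. Apply the lemma, replace $Y_j$ by a component of $Y_j\cap Z$ through $x_j$, and repeat.

Each $Y_j$ is cut at most $N$ times, so its degree never exceeds $\Lambda^N$. By (b), the hypothesis on heights persists if $H$ is multiplied by $\Lambda^{N+3}$ at each step. After $mN$ steps we have $H=\Omega/\Lambda$, so the lemma can be applied $mN+1$ times. But each step lowers $\sum_j\dim Y_j$, which was $mN$ initially. This is a contradiction. By \eqref{eq:sizes}, the number of scales is $O(N^{30}\log^4N)$. \hfill$\Box$

\section{The zeros of exponential sums}\label{sect:sums}

From now on $n$ exceeds a suitable absolute constant, and $\alpha\in(\Qb^*)^n$ is non-degenerate. All sets $W\subset\Z$ are finite.

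\subsection{Zeros around a centre}
We first apply Theorem \ref{thm:scales} to the whole sum.

\begin{proposition}\label{prop:centre}
Let $V(W)\ne0$ and $k_0\in\Z$. After removing at most $n^{100}+n\zm(\lfloor n/2\rfloor)$ elements from $W$, the numbers $|k-k_0|$, $k\in W$, are positive and have at most $n^{100}$ scales.
\end{proposition}
\begin{proof}
We may assume $k_0=0$. As $k$ runs through $W$, the spaces $V(W\cap[-|k|,|k|])$ form a chain of nonzero subspaces, so there are at most $n$ of them. Group the elements of $W$ according to this space, and consider one group $W'$. Let $\rho$ be the least value of $|k|$ in $W'$. Choose $c\in V(W\cap[-\rho,\rho])$ with minimal nonempty support $S$. Then $u(k)=\sum_ic_i\alpha_i^k$ vanishes on $W'$, and $|S|\ge2$.

Normalise so that $c_{i_0}=\alpha_{i_0}=1$ for some $i_0\in S$, and put $\delta=\max_{i\in S}h(\alpha_i)>0$. Lemma \ref{lem:circuit} gives $h(c)\le n^2(\rho\delta+1)$. Order the numbers $h(\alpha_i)$, $i\in S$, and cut at the widest gap. This splits $S$ into nonempty parts $S_1,S_2$ such that $h(\alpha_i/\alpha_j)\ge\delta/n$ for $i\in S_1$, $j\in S_2$. Let $u_1,u_2$ be the corresponding subsums.

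We first set aside three kinds of elements of $W'$. At most $\zm(\lfloor n/2\rfloor)$ elements satisfy $u_1(k)=0$, since they are zeros of both $u_1$ and $u_2$. By Lemma \ref{lem:small}, $O(n^{24})$ elements satisfy $|k|<100n^{14}/\delta$. Those with $\rho\le|k|<100n^{14}\rho$ have $O(\log n)$ scales.

Let $k$ be any other element of $W'$. Decompose $u(k)=0$ into minimal vanishing subsums. Since $u_1(k)\ne0$, one of them has an index set $S'$ that contains some $i\in S_1$ and some $j\in S_2$. Put $N=n^3$, $\beta=(\alpha_l^{\operatorname{sgn}k})_{l\in S}$ and $a=(c_l)_{l\in S}$. Then $2\delta\le\hh\le2n\delta$, and $|k|\ge100n^{14}\max(\rho,1/\delta)$ gives $h(a)\le\eps|k|\hh$.

Given $w$, order the numbers $w_l$, $l\in S'$, and cut at the widest gap. Let $F_+$ be $\sum A_lX_l$ over the upper part, and let $F_-$ be $-\sum A_lX_l$ over the lower part. By minimality of $S'$, this is a relation at $x=(\beta^{|k|},a)$. Hence $g_x(w)\ge|w_i-w_j|/n$, and
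\[
\sum_v\nu_v\,g_x(w_v)\ge\frac{2h(\alpha_i/\alpha_j)}{n}\ge\frac{2\delta}{n^2}\ge\frac{\hh}{N}.
\]
So $|k|$ is $N$-exceptional for one of two fixed vectors $\beta$. By Theorem \ref{thm:scales}, these $|k|$ have $O(n^{93})$ scales. Summing over the groups proves the proposition.
\end{proof}

\subsection{Relations from linear algebra}
The second application involves far fewer than $n$ variables. The next lemma supplies the relations for it.

\begin{lemma}\label{lem:forms}
Let $p\ge1$, $t=16p^2$, $N\ge t(2p+1)$ and $\gamma\in(\Qb^*)^t$. Let $\ell_j,\ell_j'$ $(1\le j\le t)$ be linear forms on $\Qb^p$. Assume that any $2p$ of the $\ell_j$ span the dual space, and likewise for the $\ell'_j$. Suppose that $\xi\ne0$ and $\xi'$ satisfy
\[
\gamma_j\ell_j(\xi)=\ell_j'(\xi')\qquad(1\le j\le t).
\]
Let $x=(\gamma,a)$, where $a$ lists the coefficients of the forms. Then there is a set $J$ of fewer than $8p^2$ indices such that
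\[
|w_j-w_{j'}|\le(2p+1)\,g_x(w)\qquad\text{for all }w\in\R^t\text{ and }j,j'\notin J .
\]
\end{lemma}
\begin{proof}
The rows $z_j=(\gamma_j\ell_j,-\ell_j')\in\Qb^{2p}$ annihilate $(\xi,\xi')$, so they have rank less than $2p$. Choose disjoint index sets $B_1,\dots,B_{4p+1}$ successively, so that each indexes a basis for the span of the rows not used before. Let $J$ consist of their union and of the $j$ with $\ell_j(\xi)=0$. Then $|J|\le(4p+2)(2p-1)<8p^2$.

Fix $w$ and write $g=g_x(w)$. Let $T_+$ and $T_-$ be disjoint sets indexing the $2p$ largest and the $2p$ smallest coordinates of $w$. Put $w_+=\min_{j\in T_+}w_j$ and $w_-=\max_{j\in T_-}w_j$. The relations below are read as polynomials in $\gamma$ and $a$. They have degree at most $3p$ and length at most $(2p)!$, so they satisfy the bounds in the definition.

Choose $J_+\subset T_+$ indexing a basis among the $\ell_j$, and $J_-\subset T_-$ indexing a basis among the $\ell_j'$. The determinant of the rows $z_j$, $j\in J_+\cup J_-$, is zero. Its Laplace expansion reads
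\[
\sum_{I\subset J_+\cup J_-,\ |I|=p}\pm\Big(\prod_{j\in I}\gamma_j\Big)\det(\ell_j)_{j\in I}\,\det(\ell'_j)_{j\in(J_+\cup J_-)\setminus I}=0 .
\]
The term $I=J_+$ is nonzero, and its weight exceeds that of every other term by at least $w_+-w_-$. Hence
\begin{equation}\label{eq:spread}
w_+-w_-\le g .
\end{equation}

Now let $j\notin J$. One of the sets $B_l$, call it $B$, avoids $T_+\cup T_-$, so $w_i\in[w_-,w_+]$ for $i\in B$. The row $z_j$ lies in the span of the rows $z_B=(z_i)_{i\in B}$. The row $(\ell_j,0)$ does not, because $\ell_j(\xi)\ne0$. So on suitable $|B|+1$ columns we have the relation
\[
\gamma_j\det\big(z_B,(\ell_j,0)\big)=\det\big(z_B,(0,\ell_j')\big)\ne0 .
\]
Let $e\le p$ be the number of these columns that lie in the first half. The monomials on the left contain $\gamma_j$ and $e-1$ of the $\gamma_i$, $i\in B$. Those on the right contain $e$ of these $\gamma_i$. If $w_j>w_+$, take the left side as $F_+$; if $w_j<w_-$, take it as $F_-$. In both cases
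\[
g\ge\operatorname{dist}(w_j,[w_-,w_+])-(e-1)(w_+-w_-).
\]
By \eqref{eq:spread}, every $w_j$ with $j\notin J$ is thus within $pg$ of an interval of length at most $g$.
\end{proof}

\subsection{Two distant groups of zeros}
We fix the parameters
\[
s=\lfloor n^{1/99}\rfloor,\quad t_0=16(2s+1)^2,\quad\theta=\frac1{320\,t_0^2\log n},\quad n'=\lfloor(1-\theta)n\rfloor,\quad q=n^8 .
\]
Call $W$ {\bf large} if $|W|>M:=\zm(n')+C_0n^{10}$. If $W$ is large, then every nonzero vector of $V(W)$ has more than $n'$ nonzero coordinates, and hence fewer than $\theta n$ zero coordinates. In particular $\kappa(W)\le\theta n+1$.

The following proposition is the central step. It is essential that the set $\mathcal E_\sigma$ does not depend on $W$.

\begin{proposition}\label{prop:two}
For each integer $0\le\sigma\le s$ there is a set $\mathcal E_\sigma$ of $O(s^{93})$ integers, depending only on $\alpha$ and $\sigma$, with the following property. Let $\kappa(W)>6\sigma$, and let $W_0,W_1\subset W$ be large sets with $\kappa(W_0),\kappa(W_1)\le\kappa(W)+\sigma$. If $k_0\in W_0$ and $k_1\in W_1$ satisfy
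\[
L:=|k_1-k_0|\ge q\max(\diam W_0,\diam W_1),
\]
then the scale of $L$ belongs to $\mathcal E_\sigma$.
\end{proposition}
\begin{proof}
Let $R>0$ be the least radius of a closed ball, for the metric $h(\alpha_i/\alpha_j)$, that is centred at an index and contains at least $\lceil n/2\rceil$ indices. Normalise so that the centre is $\alpha_1=1$ and the numbers $h_i=h(\alpha_i)$ are nondecreasing. Call $i$ central if $i\le\lceil n/2\rceil$; then $h_i\le R$. These choices depend only on $\alpha$.

By symmetry and translation we may assume $k_0=0$ and $k_1=L$. Put
\[
\gamma=\alpha^L,\qquad V=V(W),\qquad V_0=V(W_0),\qquad V_1=V(W_1-L).
\]
Then $V\subset V_0$ and $\gamma V\subset V_1$, each with codimension at most $\sigma$.

\emph{Step 1: vectors of small height.} Let $D$ be the set of indices that occur as the last nonzero coordinate of a vector of $V$. Define $D_0$ and $D_1$ likewise for $V_0$ and $V_1$. Then $|D|=\kappa(W)$, $D\subset D_0\cap D_1$, and $|D_0\setminus D|,|D_1\setminus D|\le\sigma$.

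For $i\in D$, let $a^{(i)}\in V_0$ be the vector whose $i$-th coordinate is $1$ and whose other coordinates in $D_0$ are $0$. Define $b^{(i)}\in V_1$ in the same way, using $D_1$. These vectors have minimal support, contained in $\{1,\dots,i\}$. Since $W_0$ is large, we get $i>n'$, and Lemma \ref{lem:small} gives $L/q>1/h_i$. Together with Lemma \ref{lem:circuit}, this yields
\begin{equation}\label{eq:ab}
Lh_i\ge q,\qquad h(a^{(i)}),\,h(b^{(i)})\le2n^2Lh_i/q\qquad(i\in D).
\end{equation}

Suppose $y\in V$ vanishes on $(D_0\cup D_1)\setminus D$. Then $y=\sum_{i\in D}y_ia^{(i)}$ and $\gamma y=\sum_{i\in D}\gamma_iy_ib^{(i)}$. Such $y$ form a space of dimension at least $|D|-2\sigma$, and each is determined by $(y_i)_{i\in D}$. Therefore
\begin{equation}\label{eq:rank}
\text{the vectors }\gamma a^{(i)}-\gamma_ib^{(i)},\ i\in D,\text{ have rank at most }2\sigma .
\end{equation}

\emph{Step 2: at most $4\sigma$ indices $i\in D$ satisfy $h_i>n^4R$.} Let $D'$ be the set of these indices, and suppose $|D'|>4\sigma$. For $i\in D'$, let $\bar a_i$ and $\bar b_i$ be the restrictions of $\gamma a^{(i)}$ and $b^{(i)}$ to the central coordinates. By \eqref{eq:ab}, both have height at most
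\[
2n^2Lh_i/q+nLR\le3n^{-2}Lh_i .
\]
The $\bar b_i$ are linearly independent, since a nonzero vector of $V_1$ has fewer than $\theta n$ zero coordinates.

Let $J$ be the set of $i\in D'$ for which $\bar a_i-\gamma_i\bar b_i$ is not a combination of the preceding such vectors. By \eqref{eq:rank}, $|J|\le2\sigma$. So some $\bar b_i$ lies outside the span of all $\bar a_j,\bar b_j$ with $j\in J$. For this $i$ we have $i\notin J$, and therefore
\[
\bar a_i-\gamma_i\bar b_i\in U:=\operatorname{span}\{\bar a_j,\bar b_j:j\in J,\ j<i\},\qquad\bar b_i\notin U .
\]
By Cramer's rule, $\gamma_i$ is a quotient of two minors formed from $\bar a_i$, $\bar b_i$ and the generators of $U$. These are at most $n$ vectors, each of height at most $3n^{-2}Lh_i$. Now \eqref{eq:minors} gives $Lh_i\le3Lh_i/n+n^2$, contrary to $Lh_i\ge q$.

\emph{Step 3: linear forms.} Put $p=2\sigma+1$. Since $|D|>6\sigma$, there is a set $I\subset D$ of $p$ indices with $h_i\le n^4R$. In particular
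\begin{equation}\label{eq:bulk}
h_{n'+1}\le n^4R,
\end{equation}
and $LR\ge n^4$ by \eqref{eq:ab}. Condition \eqref{eq:bulk} involves only $\alpha$; if it fails, we take $\mathcal E_\sigma=\emptyset$.

For $1\le j\le n$ define linear forms on $\Qb^I$ by
\[
\ell_j(\xi)=\sum_{i\in I}\xi_ia_j^{(i)},\qquad\ell_j'(\xi)=\sum_{i\in I}\xi_ib_j^{(i)} .
\]
By \eqref{eq:rank} there is $\xi\ne0$ with $\gamma_j\ell_j(\xi)=\ell_j'(\xi')$ for all $j$, where $\xi'_i=\gamma_i\xi_i$. Since $W_0$ and $W_1$ are large, a proper subspace of the dual contains $\ell_j$ for fewer than $\theta n$ values of $j$, and the same holds for the $\ell'_j$. By \eqref{eq:ab}, any list $a$ of coefficients of these forms satisfies
\begin{equation}\label{eq:ha}
h(a)\le4pn^{-2}LR .
\end{equation}

\emph{Step 4: a random list of indices.} The construction in this step depends only on $\alpha$ and $\sigma$. By \eqref{eq:bulk}, at least $n/3$ non-central indices have $R\le h_i\le n^4R$. So there is $\rho\in\{R,2R,4R,\dots\}$ such that at least $n_0:=n/(20\log n)$ non-central indices have $\rho\le h_i<2\rho$.

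Call $i'$ a partner of a central index $i$ if $h_{i'}<2\rho$ and $h(\alpha_i/\alpha_{i'})\ge\rho/2$. Each central index has at least $n_0$ partners. For $\rho\ge2R$ this is the triangle inequality. For $\rho=R$, at least $\lceil n/2\rceil+n_0$ indices have $h_{i'}<2\rho$. By minimality of $R$, fewer than $\lceil n/2\rceil$ of them are at distance less than $R$ from $i$.

Let $t=16p^2$. Form a list $j_1,\dots,j_t$ from $8p^2$ independent pairs, each consisting of a uniformly random central index followed by a uniformly random partner. Repetitions are allowed. Put $\beta=(\alpha_{j_1},\dots,\alpha_{j_t})$ and $N=4t(2p+1)=O(s^3)$. Then always
\begin{equation}\label{eq:hbeta}
\rho/2\le\hh(\beta)\le4t\rho .
\end{equation}

\emph{Step 5: $L$ is $N$-exceptional for $\beta$ with probability at least $1/2$.} Given the earlier entries, each entry of the list is uniform on a set of at least $n_0$ indices. So its form $\ell_j$ lies in a given proper subspace with conditional probability at most $\theta n/n_0\le1/(16t^2)$.

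Suppose the forms at some $2p$ positions do not span. Then at least $p$ of them lie in the span of their predecessors among these positions, and that span is proper. The probability that this happens for some choice of positions is at most
\[
\binom t{2p}\binom{2p}p(16t^2)^{-p}\le\frac14 .
\]
The same holds for the $\ell_j'$. So with probability at least $1/2$, Lemma \ref{lem:forms} applies to the listed forms and to $x=(\beta^L,a)$.

In that event, one of the $8p^2$ pairs of positions avoids the set $J$ of the lemma. Let $i,i'$ be its entries. By \eqref{eq:hbeta},
\[
\sum_v\nu_v\,g_x(w_v)\ge\frac{2h(\alpha_i/\alpha_{i'})}{2p+1}\ge\frac{\rho}{2p+1}\ge\frac{\hh(\beta)}N .
\]
Also $L\hh(\beta)\ge LR/2\ge1$. Finally, \eqref{eq:ha} gives $h(a)\le8pn^{-2}L\hh(\beta)\le\eps L\hh(\beta)$, because $pN^4=O(s^{13})$ is much smaller than $n^2$. This proves the claim.

Now let $\mathcal E_\sigma$ be the set of scales that, with probability at least $1/2$, contain an $N$-exceptional integer for $\beta$. It contains the scale of $L$. Taking expectations in Theorem \ref{thm:scales} gives $|\mathcal E_\sigma|=O(N^{31})=O(s^{93})$.
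\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $\mathcal E=\mathcal E_0\cup\mathcal E_s$. For a set $W$, let $e(W)$ be the number of $\lambda\in\mathcal E$ with $2^\lambda\le\diam W$.

Let $W$ be large with $V(W)\ne0$. Put $\sigma=0$ if $\kappa(W)\le6s$, and $\sigma=s$ otherwise. Call a subset of $W$ heavy if it is large and its value of $\kappa$ is at most $\kappa(W)+\sigma$. The set $W$ itself is heavy. Choose a heavy subset $W_0$ of least diameter, and a point $k_0\in W_0$.

By Proposition \ref{prop:centre}, all but at most $n^{100}+nM$ elements of $W$ lie in at most $n^{100}$ annuli $2^\lambda\le|k-k_0|<2^{\lambda+1}$. Cut each annulus into $2q$ intervals of length $2^\lambda/q$, and call their intersections with $W$ pieces. If a piece $W_1$ is heavy, then
\[
\diam W_0\le\diam W_1\le2^\lambda/q .
\]
Proposition \ref{prop:two} then gives $\lambda\in\mathcal E$. Since $\diam W_1<2^\lambda\le\diam W$, it follows that $e(W_1)<e(W)$.

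Let $W'$ be a piece of greatest cardinality, or the empty set if there is no piece. Then
\[
|W|\le n^{110}\max(M,|W'|),
\]
and if $W'$ is large, then $\kappa(W')>\kappa(W)+\sigma$ or $e(W')<e(W)$.

We repeat this step until we reach a set that is not large. Along the way $\kappa$ never decreases, $e$ never increases, and $\kappa\le\theta n+1$ for large sets. Hence the number of steps is at most
\[
|\mathcal E|+6s+\theta n/s+2 .
\]
Since $\theta n/s$ has order $s^{94}/\log n$ and $|\mathcal E|=O(s^{93})$, this number is $O(\theta n/s)$.

Any finite set $W$ of zeros of a nonzero sum has $V(W)\ne0$, and a sum with fewer than $n$ terms can be padded with zero coefficients. As $\theta n\le n-n'$, we conclude that
\[
\log\frac{\zm(n)+1}{\zm(n')+1}=O\Big(\frac{\theta n\log n}{s}\Big)=O\big((n-n')\,n^{-1/99}\log n\big).
\]
For all $n$ beyond some absolute $n_1$, the right side is at most
\[
0.99\,(n-n')\,n^{-1/100}\le n^{0.99}-(n')^{0.99}.
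\]
By induction, $\zm(n)+1\le(\zm(n_1)+1)\exp(n^{0.99})$ for all $n$. The number $\zm(n_1)$ is finite by \cite{ESS}, which completes the proof. \hfill$\Box$

\subsection{Proof of Corollary \ref{cor:spd}}
Let $c\ne0$. Characters are linearly independent, so $P(\gamma)=\sum_ic_i\gamma(x_i)$ does not vanish identically on $\widehat G$. By \eqref{eq:form} it suffices to show that $P$ does not vanish on $K$.

Choose a coset of $\{1\}\times m\Z^r$ on which $P$ is not identically zero, and identify this coset with $\Z^r$. If all coordinates but one are fixed, $P$ becomes an exponential sum with at most $n$ terms. By the choice of $m$, this sum is non-degenerate once equal bases are merged. By Theorem \ref{thm:main}, it vanishes identically if it vanishes on the corresponding set $K_l$.

Applying this to one coordinate after another, we see that vanishing on $\{\chi\}\times K_1\times\dots\times K_r$ would force $P$ to vanish on the whole coset. This contradicts the choice of the coset. \hfill$\Box$

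\end{document}
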